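\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qpbar}{\overline{\mathbb Q}_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fr}{\mathfrak r}
\newcommand{\be}{\mathbf e}
\newcommand{\barrho}{\overline\rho}
\newcommand{\rbar}{\overline r}
\newcommand{\tW}{\widetilde W}
\newcommand{\tw}{\widetilde w}
\newcommand{\ce}[1]{\lceil #1\rceil}
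\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\spr}{sp}

\title[Crystalline liftings over ramified fields]{Crystalline liftings over ramified fields, and weights and types in Serre's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/\Qp$ be tamely ramified of index $e$, and let $\barrho$ be a semisimple mod $p$ representation of $G_K$ of any dimension $d$. We make no genericity assumption. For $e\ge 3$ we determine the tame types of the potentially crystalline lifts of $\barrho$ of weight zero. For $e\geq 4$ and $p>5d$ we construct crystalline lifts in all predicted Serre weights, and we show that there are no other such weights if $e\ge d-1$. The lifts are potentially diagonalizable, so the same recipes give the weights and tame types of automorphic lifts.
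\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be an imaginary CM field, and let $\rbar:G_F\to\GL_d(\overline\F_p)$ be irreducible and automorphic. In its characteristic zero form, Serre's question asks for the weights, and the levels at $p$, of the automorphic representations which give rise to $\rbar$. An explicit answer is expected when $\rbar$ is semisimple at $p$ \cite{Her09,GHS18,BGK26}. By \cite{BLGGT14}, the existence half of the problem comes down to the construction of potentially diagonalizable local lifts.

The lifts which are easy to construct are sums of representations induced from characters, and in general these do not suffice. We construct the missing lifts in every dimension, as soon as the ramification index exceeds a small absolute constant. No genericity is required of the representation, the weight or the type.

We need some notation to state the results. Let $K/\Qp$ be a finite tamely ramified extension, with residue field $k$ of degree $f$ and ramification index $e$. Fix a uniformizer $\pi$ with $\pi^e\in W(k)$, and embeddings $\iota_j:\overline k\to\F:=\overline\F_p$ with $\iota_{j+1}^p=\iota_j$. For $x=a/N\in\Z_{(p)}$ let $\omega_j^x$ be the character $g\mapsto\iota_j(g(\pi^{1/N})/\pi^{1/N})^a$ of $I_K$, or its Teichm\"uller lift. Throughout, $\barrho:G_K\to\GL_d(\F)$ is semisimple, and $\tau$ is a $d$-dimensional tame inertial type. A \emph{presentation} of $\barrho$ is a tuple $(\gamma_j)_{j\in\Z/f}$ in $\Z_{(p)}^d$ such that $\barrho|_{I_K}\simeq\bigoplus_a\omega_j^{\gamma_{j,a}}$ for every $j$. Presentations of $\tau$ are defined in the same way.

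Put $\eta=(d-1,\dots,1,0)$ and $\tW=\Z^d\rtimes S_d$. For $x,y\in\R^d$, write $x\le y$ if $x$ lies in the convex hull of the permutations of $y$. A \emph{move of length $m$} replaces $y$ by $y-m(\be_a-\be_b)$, where $m\in\Z$ and $0\le m\le y_a-y_b$. For integral vectors, write $\mu'\uparrow\mu$ if $\mu'$ is obtained from $\mu$ by permutations and by moves of length divisible by $p$. This is the strong linkage order.

Let $\mu=(\mu_j)_{j\in\Z/f}$ be a tuple in $\Z^d$ with $1\le\mu_{j,a}-\mu_{j,a+1}\le p$, so that $\mu-\eta$ is a Serre weight. Choose one embedding $K\to\Qpbar$ above each $\iota_j|_k$. A lift of $\barrho$ has \emph{weight $\mu$} if its Hodge--Tate weights are $\mu_j$ at the $j$-th chosen embedding, and $\eta$ at the embeddings not chosen. The case where all $\mu_j=\eta$ is traditionally called \emph{weight zero}. Here are our two conditions.

\smallskip
\noindent\textbf{Condition (W)} on $(\barrho,\mu)$. There are a presentation $\gamma$ of $\barrho$, permutations $w_j$, and integral vectors $\mu_j'\uparrow\mu_j$ and $\nu_j\le(e-1)\eta$, such that
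$$p\gamma_{j-1}=\mu_j'+\nu_j+w_j\gamma_j\quad\text{for all }j.$$

\noindent\textbf{Condition (T)} on $(\barrho,\tau)$. There are presentations $\gamma$ of $\barrho$ and $\theta$ of $\tau$, and elements $\tw_j\in\tW$, such that $\gamma_j=\tw_j(p\gamma_{j-1})$ and
$$\ce{\theta_j+c}-\ce{\tw_j(p\theta_{j-1})+c}\le e\eta\quad\text{for all $j$ and all }c\in\R.$$

Here $\ce{x+c}$ is formed coordinatewise. Up to sign conventions, (W) is the recipe of \cite{BGK26} when $e=1$, and that of \cite{Sch08} when $d=2$. Condition (T) is the combinatorial form of the existence of a mod $p$ Kisin module for $\barrho$ with descent datum $\tau$ and admissible shape.

\begin{thm}\label{ThmW}
Suppose that $p>5d$ and $e\ge4$.
\begin{enumerate}
\item If \textnormal{(W)} holds, then $\barrho$ has a potentially diagonalizable crystalline lift of weight $\mu$.
\item If $e\ge d-1$ and $\barrho$ has a crystalline lift of weight $\mu$, then \textnormal{(W)} holds.
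\end{enumerate}
\end{thm}

\begin{thm}\label{ThmT}
Suppose that $e\ge3$; the prime $p\nmid e$ is arbitrary. The following are equivalent.
\begin{enumerate}
\item $\barrho$ has a potentially semistable lift of weight zero and type $\tau$.
\item $\barrho$ has a potentially diagonalizable lift of weight zero and type $\tau$.
\item Condition \textnormal{(T)} holds.
\end{enumerate}
\end{thm}

Theorem \ref{ThmW} covers weights in all alcoves and on all walls. For $e\ge\max(4,d-1)$ it computes the set of crystalline weights of \cite{GHS18}. In particular, that set depends only on $\barrho|_{I_K}$, and not on the chosen embeddings. The global consequence is as follows; Theorem \ref{application} lists the hypotheses.

\begin{thm}
Suppose that $\rbar$ is potentially diagonalizably automorphic, satisfies the usual Taylor--Wiles conditions, and is semisimple at each place above $p$. Under the local hypotheses of Theorem \ref{ThmW}(2), $\rbar$ has an automorphic lift of level prime to $p$ and of a given Serre weight if and only if \textnormal{(W)} holds at each place above $p$. Under those of Theorem \ref{ThmT}, it has an automorphic lift of weight zero and of given tame types if and only if \textnormal{(T)} holds at each place above $p$.
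\end{thm}

This is a statement about automorphic representations in characteristic zero. When the Weyl module of a predicted weight is reducible mod $p$, we do \emph{not} prove that its simple quotient is itself a modular weight; see Remark \ref{simple}. We also do not treat $e\le2$ or wildly ramified $K$.

\smallskip
\noindent\textbf{Remarks on some related papers.}
For $d=2$ the weight part of Serre's conjecture is proved in \cite{GLS14,GLS15}. Gao \cite{Gao15} treats arbitrary $d$ for unramified $K$, Hodge--Tate weights in $[0,p]$ and upper triangular $\barrho$, under further conditions; see \cite{Bar20} for later results in that range. Beyond it, Le, Le Hung, Levin and Morra \cite{LLHLM23} settle the case where $K$ is unramified and $\barrho$ is tame and generic. For ramified $K$ and generic $\barrho$ they obtain the extremal weights \cite{LLHLM22}. Bhatt, Gee and Kisin \cite{BGK26} prove that (W) is necessary for unramified $K$, with no genericity, and conjecture that it is sufficient. Theorem \ref{ThmW} is the ramified analogue of their conjectural equality $W^{\rm cris}=W^{\rm explicit}$. For $d=3$ and $p\ge5$, every potentially crystalline representation of weight zero is potentially diagonalizable \cite{BLL26}.

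Several of our tools come from elsewhere. The retraction in Lemma \ref{retract} is an idea of Chen and Nie \cite{CN22}, also used in \cite{BGK26}. The comparison of a Kisin module with a $\mu_p$-equivariant modification, in Proposition \ref{elim}, is the idea of \cite{BGK26}; for large $e$ it follows from an estimate in \cite{GLS14}. The successive approximation in Lemma \ref{reduction} is Kedlaya's \cite{Ked05}, and the finite map in \S\ref{pd} is Friedland's \cite{Fri77}. Proposition \ref{bundle} is close in spirit to Belkale's construction of invariants from determinants \cite{Bel04}.

\smallskip
\noindent\textbf{Strategy for the main local results.}
Kisin attaches to a filtered $\varphi$-module a bundle on the open unit disc, by modifying a constant bundle along a sequence of circles. The reduction of the first circle is a projective line with $e$ marked points. We extend the modified bundle over $0$ and $\infty$ using the exponents of $\barrho$ and $\tau$. If the resulting bundle on $\PP^1$ is trivial, then a suitable choice of $\varphi$ makes the filtered module admissible, and its reduction can be read off. No monodromy condition has to be solved, and this is why genericity plays no role.

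Triviality is a finite list of open conditions on the Hodge flags, so each condition can be checked separately. We show that three general flags are enough. After base change, the same irreducible family contains a sum of characters, which gives potential diagonalizability. What remains is to pass from (W) and (T) to the inequalities needed for triviality.

\smallskip
\noindent\textbf{Structure of the paper.}
Section 1 proves the necessity of (W) and (T). Section 2 proves the result on bundles. Section 3 contains the lifting criterion. Section 4 deduces Theorems \ref{ThmW} and \ref{ThmT}, and Section 5 gives the global application.

\smallskip
\noindent\textbf{Notations.}
All functors are covariant, and the cyclotomic character has Hodge--Tate weight $1$. Coefficients lie in a finite extension of $\Qp$, with ring of integers $\OO$, which we enlarge freely. Connected means geometrically connected. The diagonal torus of $\GL_d$ is $T$, and $z^x$ is the diagonal matrix with entries $z^{x_a}$. For $S\subset\{1,\dots,d\}$ put $x_S=\sum_{a\in S}x_a$, and put $[n]=\{1,\dots,n\}$. Let $\spr(x)=\max_a x_a-\min_a x_a$.

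Write $x\preceq y$ if $x$ is obtained from $y$ by permutations and moves. Thus $\mu'\uparrow\mu$ means $\mu'/p\preceq\mu/p$. The rank criterion for the Bruhat order on affine permutations \cite[Thm.~8.3.7]{BB05}, applied to double cosets, says that
\begin{equation}\label{tableau}
x\preceq y\iff \ce{x+c}\le\ce{y+c}\ \text{ for all }c\in\R .
\end{equation}

To separate repeated inertial characters we use marks. Number the irreducible constituents $\barrho_1,\barrho_2,\dots$ of $\barrho$ in any order. A \emph{marked presentation} is obtained from presentations of the $\barrho_l$ by adding $l\epsilon$ to each coordinate belonging to $\barrho_l$, and arranging the $d$ coordinates in any order. Here $\epsilon>0$ is sufficiently small, and $l$ is the \emph{mark} of the coordinate. The coordinates are then distinct modulo $\Z$. No relation that we use depends on the size of $\epsilon$, so we silently rescale $\epsilon$ after multiplying or dividing by $p$. We say that (W) or (T) holds \emph{with marks} if it holds with $\gamma$ a marked presentation.

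\section{Shapes of Kisin modules}

\subsection{Kisin modules with descent data}\label{kisin}
Let $L=K'(\varpi)$, where $\varpi^N=\pi$, $p\nmid N$, and $K'/K$ is unramified and contains $\mu_N$. We use the variable $u$ for $\pi$, and $v=u^{1/N}$ for $\varpi$. Let $K_\infty$ and $L_\infty=LK_\infty$ be the corresponding Kummer towers.

Objects with descent data from $L$ to $K$ decompose according to the $\iota_j$, and $\varphi$ maps the component $j-1$ to the component $j$. The lift of Frobenius fixing $\varpi$ identifies the components $j$ and $j+f$, so we take $j\in\Z/f$. An element of the $j$-th component has \emph{degree} $x\in\frac1N\Z/\Z$ if inertia acts on it by $\omega_j^x$. Thus $v$ has degree $1/N$, and $\varphi$ multiplies degrees by $p$. We use the following results, which are compatible with descent data (see \cite{CL18}).

\begin{itemize}
\item[(K1)] A filtered $\varphi$-module $D$ over $L$ gives a bundle $\cM$ on the disc $|v|<1$, with $\varphi^*\cM=\cM$ away from the conjugates of $\varpi$. On $|v|<|\varpi|^{1/p}$ it is the constant bundle $D$, with its stalk at each conjugate $\varpi'$ replaced by $\Fil^0D(\!(v-\varpi')\!)$. If $\cM$ is \'etale over the Robba ring, then $D$ is admissible, and the \'etale lattice gives the $\varphi$-module of the restriction of the Galois representation to $G_{L_\infty}$ \cite[\S\S1.2, 1.3, 2.1]{Kis06}.
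\item[(K2)] A lattice in a semistable representation has a Kisin module $\fM$, with $\fM_j$ free over $\OO[\![v]\!]$ and $(\fM/v)[1/p]=D$. The relative position of $\varphi^*\fM$ and $\fM$ at each conjugate of $\varpi$ is given by the Hodge--Tate weights. In the crystalline case $\fM$ gives $\cM$ on the disc \cite{Kis06}.
\item[(K3)] Let $D$ be a family of filtered $\varphi$-modules over a reduced affinoid. If $\cM$ is \'etale and comes from a family of $G_{L_\infty}$-representations, then $D$ comes from a family of crystalline $G_L$-representations \cite[\S8]{Hel13}.
\end{itemize}

Recall also that $G_{K_\infty}$ surjects onto the tame quotient of $G_K$. So the semisimplification of a mod $p$ representation of $G_K$ can be computed on $G_{K_\infty}$.

A \emph{norm} on a $d$-dimensional $\F(\!(u)\!)$-vector space is a family of lattices $P(c)$, $c\in\R$, which in some basis has the form $P(c)=u^{\ce{x+c}}\F[\![u]\!]^d$. We then write $P=[x]$ in that basis. We regard a lattice as the norm $[0]$ in any of its bases. On an \'etale $\varphi$-module $M=(M_j)$, the norm $\varphi P$ is $[px]$ in the image of the basis under $\varphi$. For lattices, we write $\inv(\Lambda,\Lambda')=\nu$ if $\Lambda'=u^\nu\Lambda$ in some basis of $\Lambda$.

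We will use the following standard fact. A free $\OO[\![u]\!]$-module can be modified along prescribed lattices at finitely many points of the open disc. The result is reflexive, hence free. The relative position of the two reductions is $\le$ the sum of the dominant relative positions at those points.

\begin{lemma}\label{retract}
Let $M$ be the \'etale $\varphi$-module of a tamely ramified representation $\barrho'$ with $\barrho'|_{I_K}\simeq\barrho|_{I_K}$. There are a marked presentation $\gamma$ of $\barrho$, elements $\tw_j\in\tW$ with $\gamma_j=\tw_j(p\gamma_{j-1})$, and maps $\fr$ from norms on the $M_j$ to $\R^d$, such that:
\begin{enumerate}
\item if $P=[x]$ in some basis, then $\fr(P)\in\tW x$ and $\fr(P(c))=\ce{\fr(P)+c}$;
\item $\fr(\varphi P)=\tw_j(p\,\fr(P))$ for $P$ on $M_{j-1}$;
\item $\fr(\Lambda')-\fr(\Lambda)\le\inv(\Lambda,\Lambda')$ for lattices $\Lambda,\Lambda'$.
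\end{enumerate}
\end{lemma}

\begin{proof}
The constituents of $\barrho'$ and of $\barrho$ have the same restrictions to inertia. Over a suitable $L$, the module $M$ becomes constant. Choose homogeneous constant bases $(\mathbf v_{j,a})$ which are adapted to a Jordan--H\"older filtration, and in which $\varphi$ is monomial on the graded pieces. Let $\gamma_{j,a}^0$ represent the degree of $\mathbf v_{j,a}$. The vectors $u^{-\gamma^0_{j,a}}\mathbf v_{j,a}$ form a basis of $M_j$, which we now fix. Mark $\gamma^0$ by the step of the filtration to get $\gamma$.

The stabilizer $I_j$ of $[\gamma_j]$ is an Iwahori subgroup. The matrix of $\varphi$ is an element of $I_j$ times a monomial matrix. The monomial part sends $[x]$ to $[\tw_j(px)]$, for an element $\tw_j$ with $\tw_j(p\gamma_{j-1})=\gamma_j$. In particular $\varphi$ carries $I_{j-1}$ into $I_j$.

Every norm $P$ is $I_j$-conjugate to a unique $[x]$, and we put $\fr(P)=x$. This gives (1) and (2). There is a one-parameter subgroup of $T\times(\text{loop rotation})$ which contracts $I_j$ to $T$. It takes each lattice $\Lambda$ to $[\fr(\Lambda)]$ in the limit. So (3) follows from the semicontinuity of $\inv$.
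\end{proof}

\subsection{Types}

\begin{prop}\label{necT}
Suppose that $\barrho$ has a potentially semistable lift of weight zero and type $\tau$, or that \textnormal{(T)} holds. Then \textnormal{(T)} holds with marks.
\end{prop}

\begin{proof}
By Lemma \ref{retract}, it is enough to find a module $M$ as in that lemma, and norms $P_j$ on $M_j$, such that
$$\inv((\varphi P_{j-1})(c),P_j(c))\le e\eta\quad\text{for all }c,$$
and such that $P_j=[\theta_j]$ in some bases, for a presentation $\theta$ of $\tau$. If (T) holds, take the monomial $\varphi$-module which induces $[x]\mapsto[\tw_j(px)]$, and $P_j=[\theta_j]$.

Given a lift with Kisin module $\fM$, let $P_j(c)$ be the reduction of the degree zero part of $v^{\ce{Nc}}\fM_j$. Then $(\varphi P_{j-1})(c)$ is the reduction of the degree zero part of $v^{\ce{Nc}}\varphi^*\fM_{j-1}$. Before reduction these are free $\OO[\![u]\!]$-modules. By (K2) they differ at $e$ points, with relative position $\eta$ at each.
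\end{proof}

\subsection{Weights}

\begin{lemma}\label{markW}
Suppose that a module $M$ as in Lemma \ref{retract} has lattices $\Lambda_j$ and norms $P_j$ such that, for all $j$ and $c$,
$$\inv(\Lambda_{j-1},P_{j-1}(c))\le\ce{\mu_j/p+c},\qquad \inv((\varphi P_{j-1})(0),\Lambda_j)\le(e-1)\eta .$$
Then \textnormal{(W)} holds with marks. In particular, \textnormal{(W)} implies \textnormal{(W)} with marks.
\end{lemma}

\begin{proof}
Put $m_j=\fr(\Lambda_j)$, and write $\fr(P_{j-1})=m_{j-1}+\mu_j'/p$. Lemma \ref{retract} and \eqref{tableau} give $\mu_j'\uparrow\mu_j$. They also give $m_j=\tw_j(pm_{j-1}+\mu_j'+\nu_j)$ with $\nu_j\le(e-1)\eta$. Subtracting this from $\gamma_j=\tw_j(p\gamma_{j-1})$ gives (W) for the marked presentation $(\gamma_j-m_j)$.

For the last assertion, take the monomial $\varphi$-module which induces the map $[x]\mapsto[w_j^{-1}(px-\mu_j'-\nu_j)]$, with $\Lambda_j=[0]$ and $P_{j-1}=[\mu_j'/p]$.
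\end{proof}

\begin{prop}\label{elim}
Suppose that $p>5d$ and $e\ge d-1$. If $\barrho$ has a crystalline lift of weight $\mu$, then \textnormal{(W)} holds.
\end{prop}

\begin{proof}
\textbf{The case $e\ge2p+2$.} The determinant of $\barrho$ has the presentation $(s_j)$ defined by $ps_{j-1}-s_j=(\mu_j+(e-1)\eta)_{[d]}$. Choose a presentation of $\barrho$ with $(\gamma_j)_{[d]}=s_j$ and $\spr(\gamma_j)\le1$. Choose $w_j$ so that $x_j=p\gamma_{j-1}-w_j\gamma_j$ is integral.

A vector whose sorted coordinates have gaps at most $g$ is $\le g\eta$, up to adding a scalar. This applies to $x_j$ with $g=p+1$, and to $-\mu_j$ with $g=p$. As the coordinate sums agree, $x_j-\mu_j\le(e-1)\eta$. So (W) holds.

\textbf{The case $e\le 2p+1$.} Let $\fM$ be the Kisin module of the lift, with $L=K$, and fix $j$. Let $\pi_1$ be the image of $\pi$ under the $j$-th chosen embedding, and put $y=u-\pi_1$. Let $\psi$ be the substitution $u\mapsto\pi_1^p+y^p$. Both $\varphi$ and $\psi$ map the point $\pi_1$ to $\pi_1^p$. Near $\pi_1^p$, the module $\fM_{j-1}$ is trivialized by $D_{j-1}$. Choose a basis of $D_{j-1}$ whose image under $\varphi$ splits the filtration at the chosen embedding. In this basis we define three modifications:
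\begin{itemize}
\item $\fL$ is the modification of $\varphi^*\fM_{j-1}$ at $\pi_1$ by $y^{\mu_j}$;
\item $\fL'$ is the modification of $\psi^*\fM_{j-1}$ at $\pi_1$ by $y^{\mu_j}$;
\item $\mathfrak P(c)$ is the modification of $\fM_{j-1}$ at $\pi_1^p$ by $(u-\pi_1^p)^{\ce{\mu_j/p+c}}$.
\end{itemize}
The reductions of the $\mathfrak P(c)$ form a norm $P_{j-1}$, which satisfies the first inequality of Lemma \ref{markW} with $\Lambda=\overline\fM$. We have $\fL'=\bigoplus_{m=0}^{p-1}y^m\psi(\mathfrak P(-m/p))$, and $\psi$ reduces to $\varphi$. Hence $\overline{\fL'}=(\varphi P_{j-1})(0)$. The module $\fM_j$ is a modification of $\fL$ by $\eta$ at $e-1$ points. By Lemma \ref{markW}, it remains to show that $\overline\fL=\overline{\fL'}$.

Let $\nabla$ be the operator over $d/du$ on $\fM_{j-1}$ which kills $D_{j-1}$. By \cite[Prop.~4.7]{GLS14} (see also \cite[Prop.~20.1]{Bar23}), the matrix of $u\,d/du$ on $\varphi^*\fM$, in a basis coming from $\fM$, has entries in $u^pS$, where $S$ is Breuil's divided power ring. Therefore the matrix of $p\nabla$ has entries in the ring
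$$\mathcal S=\Big\{\sum_i a_iu^i/(p\lfloor i/e\rfloor)!\ :\ a_i\in\OO\Big\}.$$
This ring is stable under $p\,d/du$, so the matrix $G_n$ of $(p\nabla)^n$ also has entries in $\mathcal S$. Use the supremum norm on the disc $|y|\le|\pi|$. Then $G_n(u^p)$ is the sum of a polynomial over $\OO$ and a term of norm at most $|p|^{p-1}=|\pi|^{e(p-1)}$.

Write $\psi(u)-u^p=p\delta$. Then $\delta\in\pi_1y\,\OO[y]$ has norm at most $|\pi|^p$. The isomorphism between the completed stalks of $\psi^*\fM_{j-1}$ and $\varphi^*\fM_{j-1}$ which is the identity on $D_{j-1}$ has matrix
$$\Psi=\sum_{n\ge0}\frac{\delta^n}{n!}\,G_n(u^p).$$
Put $h=(d-1)p$. For $0<n<p$, the $n$-th term has entries in $\pi_1\OO[y]$, up to an error of norm at most $|\pi|^{p+e(p-1)}\le|\pi|^h$. For $n\ge p$, it has norm at most $|\pi|^{n(p-e/(p-1))}\le|\pi|^{p(p-3)}\le|\pi|^h$. So modulo $y^h$, the matrix $\Psi$ is integral and reduces to the identity over $\F$. Since $\spr(\mu_j)\le h$, this truncation of $\Psi$ carries $\fL'$ to $\fL$. Hence $\overline\fL=\overline{\fL'}$.
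\end{proof}

\section{Modifications of vector bundles on the projective line}

In this section we work over $\F$. Let $\mathcal L_1,\dots,\mathcal L_d$ be line bundles on $\PP^1$, each trivialized on the formal neighbourhoods of distinct points $z_1,\dots,z_r\in\mathbb A^1$. For $g\in\GL_d^r$, let $\cE(g)\subset\bigoplus_a\mathcal L_a$ be the subsheaf which is generated at $z_i$ by the columns of $g_i(z-z_i)^\eta$, and is the whole sum elsewhere.

\begin{prop}\label{bundle}
Suppose that $r\ge3$ and $\nu^*:=(\deg\mathcal L_a)_a\le r\eta$. Then $\cE(g)$ is trivial for general $g$.
\end{prop}

\begin{proof}
Trivialize the $\mathcal L_a$ on $\mathbb A^1$. The lattice at $z_i$ is then generated by $\delta_ig_i(z-z_i)^\eta$, for a fixed $\delta_i\in T(\F[\![z-z_i]\!])$. For $\nu\in\Z^d$, let $\cE_\nu(g)$ have these lattices, and the lattice generated by $z^\nu$ at $\infty$. Call $\nu$ \emph{good} if the open set $U$ on which $\cE_\nu(g)$ is trivial is nonempty. Taking $g_i=1$ shows that $r\eta$ is good.

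\textbf{Claim.} \emph{Let $\nu$ be good and let $b\in[d]$. There is a set $B\ni b$ with $\nu_B\ge r\eta_{[|B|]}$, such that $\nu-\be_a+\be_b$ is good for all $a\in B$.}

The claim implies the proposition. Indeed, if $\nu\ne\nu^*$ is good, choose $b$ with $\nu_b<\nu^*_b$. Since $\nu_B\ge\nu^*_B$, some $a\in B$ has $\nu_a>\nu^*_a$. Then $\nu-\be_a+\be_b$ is good and is closer to $\nu^*$.

We prove the claim. For $g\in U$ there is a unique polynomial matrix
$$Y=z^\nu(1+C/z+\cdots)$$
whose columns are a basis of global sections. For $a\neq b$, a section of $\cE_{\nu-\be_a+\be_b}(g)(-\infty)$ must be a multiple of the $b$-th column of $Y$. That column is such a section exactly when $C_{ab}=0$. So $\nu-\be_a+\be_b$ is good unless $C_{ab}$ vanishes identically on $U$.

Write $Y=\delta_ig_i(z-z_i)^\eta h_i(z)$, where $h_i$ is invertible at $z_i$. Let $v^i_1,\dots,v^i_d$ be the columns of $h_i(z_i)^{-1}$. For $n<d$ put $X^i_n=h_i(z_i)^{-1}E_{n,n+1}h_i(z_i)$. This operator sends $v^i_{n+1}$ to $v^i_n$ and kills the other $v^i_m$.

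\emph{Step 1: elementary deformations.} Let $E=E_{n,n+1}$ and $y=z-z_i$, and write $h_i(z)h_i(z_i)^{-1}=1+Hy+\cdots$. The polar part of
$$(1-\lambda E/y)(1+Hy+\cdots)(1+\lambda'E/y)$$
is $(\lambda'-\lambda-\lambda\lambda'H_{n+1,n})E/y$. So for general $\lambda\in\F$, replacing $g_i$ by $g_i(1+\lambda E)$ replaces $Y$ by
\begin{equation}\label{move}
Y\Big(1+\frac{\lambda'X^i_n}{z-z_i}\Big),\qquad \lambda'=\frac{\lambda}{1-\lambda H_{n+1,n}} .
\end{equation}
This adds $\lambda'X^i_n$ to $C$. For $l\ne i$, it multiplies $h_l(z_l)$ on the right by $1+\lambda'X^i_n/(z_l-z_i)$.

\emph{Step 2: an invariant subspace.} Let $S_i$ be the set of $n$ such that the coefficient of $v^i_n$ in $\be_b$ is not identically zero on $U$. Put
$$Q_i=\langle v^i_n:n\in S_i\rangle,\qquad Q_i'=\langle\be_b,\ X^i_n\be_b:n<d\rangle .$$
The relation $\be_b\in Q_l$ holds on all of $U$. Applying \eqref{move}, we get $Q_i'\subset Q_l$ for $l\ne i$. At a general point, $Q_i'$ is spanned by $\be_b$ and the vectors $v^i_{n-1}$ with $1<n\in S_i$. These are independent, because $\be_b$ involves $v^i_{\max S_i}$. Hence $\dim Q_i\le\dim Q'_i\le\dim Q_l$.

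By symmetry, $Q_i'=Q_l$ for all $l\ne i$. Since $r\ge3$, all the spaces $Q_i$ and $Q_i'$ are equal to one space $Q$. It is stable under every $X^i_n$, since $X^i_nQ_i\subset Q_i'$.

\emph{Step 3: $Q$ is a coordinate subspace.} Fix $z_0\in\mathbb A^1$ distinct from the $z_i$. The deformation \eqref{move} changes neither $Q$ (computed as $Q_l$ with $l\ne i$) nor $Y(z_0)Q$. Nor does right multiplication of $g_i$ by a lower triangular matrix. These operations generate $\GL_d^r$, so both subspaces are independent of $g$.

Left multiplication of all the $g_i$ by $t\in T$ replaces $Y$ by $tYt^{-1}$ and $Q$ by $tQ$. So both subspaces are $T$-stable, and $Q=\F^B$ for a set $B\ni b$. The principal minor $\det Y_{BB}$ is monic of degree $\nu_B$. Hence $Y(z_0)Q=\F^B$ for general $z_0$, and the columns of $Y$ indexed by $B$ lie in $\F[z]^B$.

For general $g_i$, the space $g_i^{-1}\F^B$ projects isomorphically to the first $|B|$ coordinates. So $\det Y_{BB}$ vanishes to order at least $\eta_{[|B|]}$ at each $z_i$, and $\nu_B\ge r\eta_{[|B|]}$.

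Finally, suppose that $a\neq b$ and that $C_{ab}$ vanishes identically. By Step 1, the $a$-th coordinate of every $X^i_n\be_b$ is zero. Since $Q=Q_i'$, this gives $a\notin B$. The claim follows.
\end{proof}

\section{A criterion for potentially diagonalizable lifts}

\begin{thm}\label{criterion}
Let $\gamma$ be a marked presentation of $\barrho$, and $\theta$ a presentation of $\tau$. Let $w_j\in S_d$ satisfy $w_j(p\theta_{j-1})\equiv\theta_j\bmod\Z^d$. Put
$$\alpha_j=\gamma_j-\theta_j,\qquad\beta_j=w_j(p\alpha_{j-1}),\qquad\gamma_j'=\beta_j+\theta_j .$$
Number the embeddings of $K$ above $\iota_j$ by $1\le i\le e$. Let $3\le r\le e$, and let $\mu_{j,i}\in\Z^d$, with $\mu_{j,i}=\eta$ for $i\le r$. Suppose that
\begin{equation}\label{ineq}
\ce{\gamma_j'+c}-\ce{\gamma_j+c}-\sum_{i>r}\mu_{j,i}\le r\eta\quad\text{for all $j$ and all }c\in\R.
\end{equation}
Then $\barrho$ has a potentially diagonalizable lift of type $\tau$ with Hodge--Tate weights $(\mu_{j,i})$.
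\end{thm}

The proof occupies this section. In exponents and in degrees we set $\epsilon=0$.

\subsection{A family of filtered modules}\label{family}
Choose $L$ as in \S\ref{kisin} so that all $N\gamma_j$ and $N\theta_j$ are integral. Let $\varpi_j$ be the image of $\varpi$ under an embedding above $\iota_j$. On the $j$-th component put $z=v/\varpi_j$. The conjugates of $\varpi$ are the points $z\in\mu_{eN}$, which remain distinct over $\F$. Their $\mu_N$-orbits correspond to the embeddings of $K$. Choose $z_i$ in the $i$-th orbit.

To $x=(g_{j,i},t_j)\in\GL_d^{ef}\times T^f$ we attach a filtered $\varphi$-module $D(x)$ with descent data of type $\tau$:
\begin{itemize}
\item $D_j=\Qpbar^d$, with $\be_a$ of degree $\theta_{j,a}$;
\item $\varphi:D_{j-1}\to D_j$ has matrix $\varpi_j^{-N\beta_j}\,t_jw_j\,\varpi_{j-1}^{N\alpha_{j-1}}$;
\item the filtration at $z_i$ is split by the columns of $g_{j,i}$, placed in filtration degrees $-\mu_{j,i}$. The filtrations at the other points are its $\mu_N$-translates.
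\end{itemize}

Let $\cE_j(x)$ be the following $\mu_N$-equivariant modification of the trivial bundle on $\PP^1$. It is generated by $z^{N\alpha_j}$ at $0$, by $z^{N\beta_j}$ at $\infty$, by $g_{j,i}(z-z_i)^{\mu_{j,i}}$ at $z_i$, and by the translates of the latter at the other points of $\mu_{eN}$. This makes sense over $\OO$. Let $\cU\subset\GL_d^{ef}\times T^f$ be the open $\OO$-subscheme on which all $\cE_j$ are trivial. Over $\cU$, the bundle $\cE_j$ has a unique basis of sections of the form
$$Y_j=z^{N\alpha_j}A_j(z)=z^{N\beta_j}B_j(1/z),\qquad B_j(0)=1 .$$
Here $A_j$ and $B_j$ are invertible matrices of power series, whose coefficients are regular functions on $\cU$. The $a$-th column of $Y_j$ has degree $\gamma'_{j,a}$.

By (K1), $Y_j$ is a basis of $\cM_j$ on $0<|v|<|\varpi|^{1/p}$. Since $w_j(p\alpha_{j-1})=\beta_j$, the matrix of $\varphi$ in these bases, on the annulus $|\varpi|<|v|<|\varpi|^{1/p}$, is
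\begin{equation}\label{Phi}
\Phi_j=B_j(\varpi_j/v)^{-1}\,t_jw_j\,A_{j-1}(v^p/\varpi_{j-1}).
\end{equation}
Put $C_j=t_jw_jA_{j-1}(0)$ and $R=C_f\cdots C_1$. The matrix $C_j$ multiplies degrees by $p$.

For each orbit $o$ of multiplication by $p^f$ on the degrees, let $\chi_o$ be the characteristic polynomial of $R^{|o|}$ on one graded piece in $o$. This defines a morphism $\chi:\cU\to\mathcal Q$, where $\mathcal Q$ is a product of spaces of monic polynomials with invertible constant term. A constant graded $\varphi$-module over $\F$ corresponds to a tame representation. In this way $\mathcal Q(\F)$ classifies the semisimple representations of $G_K$ with the same restriction to $I_K$ as $\barrho$.

\begin{lemma}\label{dominant}
The special fibre of $\cU$ is nonempty, and it dominates that of $\mathcal Q$.
\end{lemma}

\begin{proof}
Work over $\F$. Fix $j$, $c_0\in\frac1N\Z$ and $m\in\Z$, and put $c=c_0-m\epsilon$. Let $\mathcal F$ be the sheaf on $\PP^1/\mu_N$ of sections $(s_a)_a$ of $\cE_j$ of degree $-c_0$ which satisfy two conditions:
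\begin{itemize}
\item the coefficient of $z^{N\alpha_{j,a}}$ in $s_a$ at $0$ is zero if $\gamma_{j,a}$ has mark $>m$;
\item the coefficient of $z^{N\beta_{j,a}}$ in $s_a$ at $\infty$ is zero if $\gamma'_{j,a}$ has mark $\le m$.
\end{itemize}
A monomial $z^{Ny}\be_a$ has degree $-c_0$ when $n=y+\theta_{j,a}+c_0$ is an integer. The conditions at $0$ and $\infty$ then read $\ce{\gamma_{j,a}+c}\le n$ and $n<\ce{\gamma'_{j,a}+c}$.

Take $g_{j,i}=1$ for $i>r$. Then $\mathcal F(1)$ is a bundle as in Section 2, whose degree vector $\nu^*$ is the left side of \eqref{ineq}. By Proposition \ref{bundle}, $\mathcal F$ has no cohomology for general $(g_{j,i})_{i\le r}$. There are only finitely many different sheaves $\mathcal F$, so a single $g$ works for all of them.

For large $m$, these sheaves are the graded pieces of the pushforward of $\cE_j(-\infty)$. Hence $\cE_j$ is trivial. For arbitrary $m$, the vanishing of $H^0(\mathcal F)$ says that in degree $-c_0$, the minor of $A_j(0)$ on the rows and columns of mark $>m$ is nonzero. The same then holds for every $C_j$.

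Fix this $g$, and let each $t_j$ act by a variable $X_l$ on the coordinates of mark $l$. Let $l_1>l_2>\cdots$ be the marks occurring in the orbit $o$; each occurs once in each degree. Order monomials lexicographically, with larger marks first. The $n$-th coefficient of $\chi_o$ is, up to sign, the trace on the $n$-th exterior power. By the above, its leading monomial is $(X_{l_1}\cdots X_{l_n})^{f|o|}$. So the coefficients of all the $\chi_o$ are algebraically independent.
\end{proof}

\subsection{The reductions}
For an $\OO$-scheme $X$ of finite type, let $X^{\rm an}$ be the Berkovich analytification of its generic fibre. Let $X_0\subset X^{\rm an}$ be the compact set of integral points. The next lemma does not use \eqref{ineq}.

\begin{lemma}\label{reduction}
There is an open neighbourhood $\cV$ of $\cU_0$ in $\cU^{\rm an}$ with the following properties.
\begin{enumerate}
\item Let $x\in\cV(\Qpbar)$ be such that the eigenvalues of $R(x)$ are units. Then $D(x)$ comes from a representation $V(x)$, whose semisimplified reduction is classified by the reduction of $\chi(x)$.
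\item Let $Z\to\cV$ be a morphism from a connected strictly analytic space, along which the characteristic polynomial of $R$ is constant, with unit roots. If $V(x)$ is potentially diagonalizable for one $x\in Z(\Qpbar)$, then it is so for all.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $s\in p^{\mathbb Q}$ with $|\varpi|<s<|\varpi|^{1/p}$, and use the Gauss norm on $|v|=s$. Write $\Phi_j=(1+\Delta_j)C_j$. On $\cU_0$ we have $\|C_j^{\pm1}\|=1$, and \eqref{Phi} gives
$$\|\Delta_j\|\le\max(|\varpi|/s,\ s^p/|\varpi|)<1 .$$
Fix $\delta<1$ larger than this bound. Define $\cV$ by $\|\Delta_j\|<\delta$ and $\|C_j^{\pm1}\|<\kappa$, where $\kappa>1$ is sufficiently close to $1$. We work at a point of $\cV$, or over a reduced affinoid mapping to $\cV$.

Let $\Delta_j^+$ be the part of $\Delta_j$ with strictly positive powers of $v$. Change the $j$-th basis by $1+\Delta_j^+$, which is invertible on $|v|\le s$. We have $\|\varphi(\Delta_j^+)\|\le s^{p-1}\|\Delta_j^+\|$. So the new $\Delta_j$ still have norm $<\delta$, and $\max_j\|\Delta_j^+\|$ has been multiplied by at most $\max(\delta,\kappa^2s^{p-1})<1$.

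Iterating, we get homogeneous bases $\mathbf y_j$ of $\cM_j$ on $s^p\le|v|\le s$ in which $\Delta_j$ involves no positive power of $v$. The matrix $\Phi_j$ is now holomorphic and invertible on $|v|\ge s$. So the relation $\varphi(\mathbf y_{j-1})=\mathbf y_j\Phi_j$ extends the bases to $s^p\le|v|<1$. All coefficients of $\Delta_j$ have norm $<\delta$.

Suppose that $R$ has unit eigenvalues. By the Cayley--Hamilton theorem, all products of consecutive $C_j$, of any length, have norm at most $\kappa^{f(d+1)}$.

(1) The lattice $\Lambda_0=\sum_{n\ge0}R^n\OO^d$ is graded, and $R\Lambda_0=\Lambda_0$. Put $\Lambda_j=C_j\Lambda_{j-1}$. Passing to homogeneous bases of these lattices multiplies norms by at most a fixed power of $\kappa$. So in the new bases $\Phi_j\in\GL_d(\OO[\![v^{-1}]\!])$, and $\Phi_j$ has the same reduction as $C_j$. Thus $\cM$ is \'etale, and its reduction is the constant graded $\varphi$-module $(\Lambda_j\otimes\F,C_j)$. Now apply (K1).

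(2) We may assume that $Z$ is a reduced connected affinoid. Let $P$ be the characteristic polynomial, and choose $m\ge1$ with $X^m\equiv1\bmod(P,p)$. The matrix of $\varphi^{fm}$ is $R^m$ plus a sum of words which involve at least one Frobenius twist of a $\Delta_j$. The bounds above show that it is $1$ plus a matrix of norm $<1$. So after an unramified extension of $L$, the module $\cM$ has an \'etale lattice which is trivial modulo a topologically nilpotent ideal. Such a lattice comes from a family of $G_{L_\infty}$-representations.

By (K3), the $V(x)|_{G_L}$ form a continuous family, which we may assume to be free. After a further finite extension, its matrices are $\equiv1\bmod p$. This gives a map from $Z$ to the generic fibre of a crystalline lifting ring of the trivial representation. That generic fibre is regular \cite[Thm.~3.3.8]{Kis08}, so $Z$ maps into one irreducible component. This proves (2), by the definition in \cite[\S1.4]{BLGGT14}.
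\end{proof}

\subsection{Proof of Theorem \ref{criterion}}\label{pd}

\emph{Step 1: the choice of $L$.} Averaging \eqref{ineq} over $c\in[0,1]$ gives
$$\beta_j-\alpha_j-\sum_{i>r}\mu_{j,i}\le r\eta .$$
The left side lies in $\Z_{(p)}^d$, and in the relative interior of a face of the polytope. The differences of the permutations of $\eta$ belonging to that face generate the lattice of integral vectors parallel to it. By density of $\Z_{(p)}$ in $\R$, the left side equals $\sum_wn_w\,w\eta$ with $0\le n_w\in\Z_{(p)}$ and $\sum n_w=r$. We can therefore choose $N$ so that each $N(\beta_j-\alpha_j)$ is a sum of $eN$ vectors, of which $N$ are permutations of $\mu_{j,i}$ for each $i$.

Choose $\overline x\in\cU(\F)$. Choose $m=[K':K]$ divisible by $d!$ and such that $R(\overline x)^m=1$.

Apply \S\ref{family} to the field $L$ itself, with the trivial type and the exponents $N\alpha_j,N\beta_j$. We get $\cU_L$, $\cV_L$ and $R_L$. Restriction to $L$ is a morphism $\cU\to\cU_L$ which pulls $R_L$ back to $R^m$. Let $\cU'\subset\cU_L$ be the open subscheme on which all principal minors of $R_L$ are invertible. It contains the image of $\overline x$.

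By the choice of $N$, there is $x_1\in\cU_L(\OO)$ for which all the $g$'s are permutation matrices, and the bundles are sums of line bundles of degree $0$. Since $d!\mid m$, the matrix $R_L(x_1)$ is diagonal, so $x_1\in\cU'(\OO)$. Let $T$ act on $\cU_L$ through the last torus coordinate, so that $R_L(tx)=tR_L(x)$. For every $t$, the module $D(tx_1)$ is a sum of filtered modules of rank one.

\emph{Step 2: a finite map.} Let $\mathcal P$ be the scheme of monic polynomials of degree $d$ with invertible constant term. Consider
$$\sigma:\cU'\times T\to\cU'\times\mathcal P,\qquad(x,t)\mapsto(x,\det(X-tR_L(x))).$$
Up to sign, the $n$-th coefficient of this polynomial is $\sum_{|I|=n}\det(R_L)_{II}\prod_{a\in I}t_a$. These forms have no common zero other than $t=0$, as one sees by taking $n$ to be the number of nonzero $t_a$. So $\sigma$ is finite and flat.

If $\sigma(x,t)$ is integral, then $t$ is integral, and so $tx\in\cV_L$. The set $\mathcal P_0$ is compact. The set $\cU'_0$ is connected, because $\cU'$ is smooth with irreducible special fibre. Hence $\cU_0'$ has a connected open neighbourhood $\mathcal W$ in $\cU'^{\,\rm an}$ such that $tx\in\cV_L$ whenever $\sigma(x,t)\in\mathcal W\times\mathcal P_0$.

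\emph{Step 3: the lift.} Let $\xi\in\cU_0$ be the Gauss point, which lies over the generic point of the special fibre. It maps into $\cU_0'$. Let $\cV'$ be the open set of points of $\cV$ which map into $\mathcal W$ and at which $\chi$ is smooth. By Lemma \ref{dominant}, $\chi(\xi)$ is the Gauss point of $\mathcal Q_0$. By generic smoothness in characteristic zero, $\xi\in\cV'$.

Smooth morphisms are open \cite[\S3.7]{Ber93}, and the Gauss point lies in the closure of each residue class of $\mathcal Q_0$. So there is $x\in\cV'(\Qpbar)$ such that $\chi(x)$ reduces to the point classifying $\barrho$. By Lemma \ref{reduction}(1), $V(x)$ has semisimplified reduction $\barrho$. After enlarging $\OO$, it has a lattice with reduction $\barrho$. It has the required type and Hodge--Tate weights by construction.

Let $P$ be the characteristic polynomial of $R_L(x)$. Let $Z$ be the connected component of $\sigma^{-1}(\mathcal W\times\{P\})$ which contains $(x,1)$. It is finite and flat over the connected space $\mathcal W$, so it contains a point $(x_1,t)$. The representation $V(tx_1)$ is a sum of crystalline characters. By Lemma \ref{reduction}(2) for $L$, the representation $V(x)$ is potentially diagonalizable. \qed

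\section{Main local results: crystalline lifting theorems}

\subsection{Lifts of a given type}

\begin{proof}[Proof of Theorem \ref{ThmT}]
Clearly (2) implies (1), and (1) implies (3) by Proposition \ref{necT}. Assume (3). By the same proposition, (T) holds with marks. Acting by $\tW$ on each pair $(\gamma_j,\theta_j)$, we may assume that all $\gamma_j$ lie in the base alcove $\mathbf a$.

Order each orbit $\tW\theta_j$ by the Bruhat order. It is generated by the relations $sx<x$, where $s$ is the reflection in a wall separating $x$ from $\mathbf a$. Put $F_j(x)=\tw_j(px)$. This map takes walls to walls and $\gamma_{j-1}$ to $\gamma_j$, so it preserves the order.

Let $\Adm\subset\tW$ be the set of elements which lie below the translation by some permutation of $-e\eta$. By the vertexwise criterion \cite[Thm.~1.3]{HH17}, for $y\in\overline{\mathbf a}$ with stabilizer $W_y$ we have
\begin{equation}\label{vertex}
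W_y\Adm W_y=\{a\in\tW:\ \ce{y+c}-\ce{ay+c}\le e\eta\text{ for all }c\}.
\end{equation}
We also use the standard inclusion
\begin{equation}\label{central}
x\Adm\subset\Adm\cdot\{x':x'\le x\}\qquad(x\in\tW).
\end{equation}
To check it, note that elements of length zero normalize $\Adm$, so we may take $x=s$ simple. Let $a\le t$, where $t$ is one of the defining translations. If $st<t$, then $sa\le t$. Otherwise $sa\le(sts)s$, and so $sa\in\Adm\cup\Adm s$.

For $\theta\in\tW\theta_j$, put $\mathcal A(\theta)=\{a\theta':a\in\Adm,\ \theta'\le\theta\}$. By the subword property, this set is closed under going down in the order. By (T) and \eqref{vertex}, we can write $\theta_j=xy$ and $F_j(\theta_{j-1})=xay$, with $y\in\overline{\mathbf a}$, $x\in\tW$ and $a\in\Adm$. Then \eqref{central} gives
\begin{equation}\label{loose}
F_j(\theta_{j-1})\in\mathcal A(\theta_j)\quad\text{for all }j.
\end{equation}

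Replace $(\theta_j)$ by a minimal tuple in the same orbits which satisfies \eqref{loose}. Write $F_j(\theta_{j-1})=a_j\theta_j'$ with $a_j\in\Adm$ and $\theta_j'\le\theta_j$. Then $F_j(\theta'_{j-1})\le a_j\theta'_j$, so $(\theta_j')$ satisfies \eqref{loose} too. By minimality, $\theta_j'=\theta_j$.

Let $w_j$ be the linear part of $a_j^{-1}\tw_j$. This element of $\tW$ sends $p\theta_{j-1}$ to $\theta_j$, and $p\gamma_{j-1}$ to $a_j^{-1}\gamma_j$. So in the notation of Theorem \ref{criterion} we have $\gamma_j'=a_j^{-1}\gamma_j$. The vector $\ce{\gamma_j'+c}-\ce{\gamma_j+c}$ is a permutation of $\ce{\gamma_j+c}-\ce{a_j\gamma_j+c}$, which is $\le e\eta$ by \eqref{vertex}. Theorem \ref{criterion}, with $r=e$, gives (2).
\end{proof}

\subsection{Lifts of a given weight}
The first lemma removes the linkage from (W), at the cost of changing the presentation.

\begin{lemma}\label{fold}
If $\lambda'\uparrow\lambda$ and $y'\in\R^d$, there is $y\preceq y'$ with $(\lambda'+y')/p\preceq(\lambda+y)/p$.
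\end{lemma}

\begin{proof}
It is enough to treat a single move $\lambda'=\lambda-m(\be_a-\be_b)$, where $p\mid m$ and $0\le m\le n:=\lambda_a-\lambda_b$. If $n+y'_a-y'_b\ge m$, take $y=y'$. Otherwise $y_b'-y_a'>n-m$, so $y''=y'-(n-m)(\be_b-\be_a)$ is obtained from $y'$ by a move. If $s$ is the transposition of $a$ and $b$, then $\lambda'+y'=s\lambda+y''$. Take $y=sy''$.
\end{proof}

\begin{lemma}\label{subtract}
Let $r\ge3$ and $h=\lfloor(r-1)/2\rfloor$. Let $x,y\in\Z^d$ be weakly decreasing. Suppose that $x\le y+r\eta$, and that $y_a-y_b\le b-a+h$ for all $a<b$. Then $x-y\le r\eta$.
\end{lemma}

\begin{proof}
Let $S\subset[d]$ have $l$ elements. We must show that $x_S-y_S\le r\eta_{[l]}$. This is clear if $S=[l]$. Otherwise put $n=|S\setminus[l]|\ge1$ and $m=\eta_{[l]}-\eta_S$. Then $m\ge n^2\ge2n-1$.

Put $z=y+r\eta$, and consider the polytope of weakly decreasing real vectors $x'\le z$. For each $i<d$ it has the two defining inequalities $x'_i\ge x'_{i+1}$ and $x'_{[i]}\le z_{[i]}$. They cannot both be equalities, since $z$ is strictly decreasing. So at a vertex exactly one of them is an equality for each $i$. That is, a vertex is obtained by averaging $z$ over the blocks of a partition of $[d]$ into intervals.

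This averaging turns $\eta$ into $(\eta+w\eta)/2$, where $w$ reverses each block. Therefore
$$x_S\le y_{[l]}+\tfrac r2(\eta_S+\eta_{[l]})=y_{[l]}+r\eta_{[l]}-rm/2 .$$
Pairing $[l]\setminus S$ with $S\setminus[l]$ gives $y_{[l]}-y_S\le m+nh$. Finally,
$$rm+1-2(m+nh)\ge(r-2)(2n-1)+1-n(r-1)=(r-3)(n-1)\ge0 .$$
So $x_S-y_S\le r\eta_{[l]}+\frac12$, and the left side is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmW}]
Part (2) is Proposition \ref{elim}. For (1), put $r=e-1$. By Lemma \ref{markW}, (W) holds with marks. Lemma \ref{fold} gives vectors $y_j$ with
$$y_j\preceq\nu_j+w_j\gamma_j,\qquad\gamma_{j-1}\preceq\delta_{j-1}:=(\mu_j+y_j)/p .$$
Moves preserve the coordinates modulo $\Z$, so $\delta$ is a marked presentation of $\barrho$. Let a superscript $+$ denote the decreasing rearrangement. By \eqref{tableau},
\begin{equation}\label{dom}
\ce{y_j^++c}\le\ce{\gamma_j^++c}+r\eta\le\ce{\delta_j^++c}+r\eta\quad\text{for all }c.
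\end{equation}

Next we bound the gaps of $\delta_j^+$. Ignoring $\epsilon$, Condition (W) gives
$$(p-1)\max_j\spr(\gamma_j)\le(d-1)(p+r).$$
Since $p>5d$ and $e\ge4$, it follows that
$$\spr(y_j)\le(d-1)r+\spr(\gamma_j)\le\frac{(d-1)pe}{p-1}<\frac{pe}5\le ph,$$
with $h$ as in Lemma \ref{subtract}. The $a$-th largest coordinate of $\mu_j+y_j$ lies between $\mu_{j,a}+\min y_j$ and $\mu_{j,a}+\max y_j$. Hence $\delta^+_{j,a}-\delta^+_{j,b}<b-a+h$ for all $j$ and all $a<b$. So $\ce{\delta_j^++c}$ satisfies the gap condition of Lemma \ref{subtract}, and \eqref{dom} gives
$$\ce{y_j^++c}-\ce{\delta_j^++c}\le r\eta .$$

Apply Theorem \ref{criterion} with $\theta=0$ and $\mu_{j,e}=\mu_j$. For the marked presentation, take $\delta_j$ rearranged so that its coordinates are ordered like those of $y_j$. Choose the permutations so that $\beta_j=\mu_j+y_j$. The last inequality is then \eqref{ineq}. The lift has trivial type, so it is crystalline.
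\end{proof}

\section{Application to weights and types in Serre's conjecture}

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Suppose that $\zeta_p\notin F$, and that each place $v\mid p$ of $F^+$ splits in $F$. Choose a place $\tilde v$ above each such $v$, and let $e_v$ be its ramification index over $p$. Fix $\iota:\Qpbar\simeq\mathbb C$. For a regular algebraic conjugate self-dual cuspidal (RACSDC) representation $\Pi$ of $\GL_d(\mathbb A_F)$, let $r_{p,\iota}(\Pi)$ be its Galois representation. We call $\Pi$ an \emph{automorphic lift} of the reduction of $r_{p,\iota}(\Pi)$. Its weight and type at $\tilde v$ are by definition those of $r_{p,\iota}(\Pi)|_{G_{F_{\tilde v}}}$.

\begin{thm}\label{application}
Suppose that $p>2(d+1)$. Let $\rbar:G_F\to\GL_d(\F)$ satisfy the following conditions.
\begin{itemize}
\item $\rbar|_{G_{F(\zeta_p)}}$ is irreducible, and $\rbar$ is ramified only at places split over $F^+$.
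\item $\rbar$ has an automorphic lift $\Pi_0$ such that $r_{p,\iota}(\Pi_0)$ is potentially diagonalizable at all places above $p$.
\item For each $v\mid p$, we have $p\nmid e_v$, and $\barrho_v:=\rbar|_{G_{F_{\tilde v}}}$ is semisimple.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item Suppose that $p>5d$ and that all $e_v\ge4$. Let $\mu_v-\eta$ be a Serre weight for each $v\mid p$. If each $(\barrho_v,\mu_v)$ satisfies \textnormal{(W)}, then $\rbar$ has an automorphic lift of level prime to $p$ and weight $(\mu_v)$. The converse holds if all $e_v\ge d-1$.
\item Suppose that all $e_v\ge3$. Let $\tau_v$ be a tame inertial type for each $v\mid p$. Then $\rbar$ has an automorphic lift of weight zero and types $(\tau_v)$ if and only if each $(\barrho_v,\tau_v)$ satisfies \textnormal{(T)}.
\end{enumerate}
\end{thm}

\begin{proof}
The representation $r_{p,\iota}(\Pi)$ is potentially semistable above $p$, and it is crystalline there exactly when $\Pi$ has level prime to $p$ \cite{Car14}. After enlarging $\OO$, its restriction to $G_{F_{\tilde v}}$ has a lattice with reduction $\barrho_v$. So necessity follows from Theorems \ref{ThmW}(2) and \ref{ThmT}.

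For sufficiency we use \cite[Thm.~4.4.1]{BLGGT14}. Under our first two conditions, it says the following. Suppose given local lifts at the places above $p$ and at the ramified places of $\rbar$, those above $p$ being regular and potentially diagonalizable. Then there is an automorphic lift whose local restrictions lie on the same irreducible components as the given lifts. Above $p$, we take the lifts from Theorem \ref{ThmW}(1) or Theorem \ref{ThmT}. At the other places, we take the restrictions of $r_{p,\iota}(\Pi_0)$. Hodge--Tate weights and inertial types are constant on components, so the resulting automorphic lift is as required.
\end{proof}

\begin{rem}\label{simple}
On a definite unitary group as in \cite{BLGG18}, an automorphic lift of level prime to $p$ and weight $\mu$ exists exactly when some constituent of the reduced Weyl module of highest weight $\mu-\eta$ is a modular Serre weight, up to the duality fixed by the conventions. So for $e_v\ge\max(4,d-1)$, every modular Serre weight satisfies (W). Conversely, a weight satisfying (W) is modular whenever no other constituent of its Weyl module satisfies (W). This includes every weight whose Weyl module is irreducible mod $p$. In the remaining cases, our argument does not identify the modular constituent.
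\end{rem}

\end{document}
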